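\documentclass[11pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\title{Crux, girth and exact clique subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph of average degree $d$ need not contain a clique subdivision of order larger than $d+1$. Mader proved that the order $d+1$ is attained once the girth is large enough. K\"uhn and Osthus showed that for large $d$ girth $1000$ suffices, and that girth $15$ suffices if the minimum degree is $d$. We determine the optimal girth in Mader's theorem: for all large $d$, every graph with average degree at least $d$ and girth at least $7$ contains a $K_{d+1}$-subdivision. We also prove that
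\begin{itemize}
\item for girth $6$ the conclusion fails even asymptotically;
\item girth $5$ and minimum degree $d$ force a $K_{d+1}$-subdivision, as Mader asked in 1999, unless some subgraph is within a polylogarithmic factor of being an extremal $C_4$-free graph;
\item a subgraph whose crux has size $k\log^{10}k$ links any $k$ vertices that cannot be separated from it.
\end{itemize}
\end{abstract}

\section{Introduction}

A \emph{$K_t$-subdivision} consists of $t$ \emph{core vertices} and internally disjoint paths, one between each pair of them. By the theorem of Bollob\'as and Thomason~\cite{BT98} and of Koml\'os and Szemer\'edi~\cite{KS}, average degree $d$ forces a clique subdivision of order $\Omega(\sqrt d)$. Dense bipartite graphs have too few vertices to hold a larger one. In a graph with more room, one may hope to reach the order $d+1$, which no $d$-regular graph can exceed.

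The available room is measured by the crux, introduced by Haslegrave, Hu, Kim, Liu, Luan and Wang~\cite{crux}. Write $d(G)$ for the average degree of $G$.

\begin{defn}[Crux]
The \emph{crux size} $c(G)$ is the least order of a non-empty subgraph of $G$ with average degree at least $d(G)/100$.
\end{defn}

Im, Kim, Kim and Liu~\cite{IKKL} found a clique subdivision of order $\Omega(t/(\log\log t)^6)$ in every graph $G$, where $t=\min\{d(G),\sqrt{c(G)/\log c(G)}\}$, and Yang and Yang~\cite{YY} removed the iterated logarithm. For $C_4$-free graphs, Liu and Montgomery~\cite{LM} had already obtained the order $\Omega(d(G))$, following work of Balogh, Liu and Sharifzadeh~\cite{BLS}. Thus, up to a constant factor, the degree is the only constraint in a locally sparse graph. We ask when it is \emph{exactly} the only constraint.

\subsection{Girth and subdivisions}
Mader~\cite{M98} proved that minimum degree $d$ and sufficiently large girth force a $K_{d+1}$-subdivision. K\"uhn and Osthus showed that girth $27$ is enough for every $d$~\cite{KO06}, and girth $15$ for large $d$~\cite{KO02}. Mader conjectured~\cite{M99} and later proved~\cite{M01} that minimum degree $d$ may be weakened to average degree $d$, and in fact to $d-1+\eps$. Under this weaker hypothesis, K\"uhn and Osthus~\cite{KO04} obtained the girth bound $1000$ for $d\ge d_0(\eps)$. For recent induced versions, see~\cite{GH,KW}. Our main result is the following.

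\begin{theorem}\label{thm:main}
For every sufficiently large integer $d$, a graph $G$ contains a $K_{d+1}$-subdivision if
\begin{itemize}
\item[(i)] $G$ has girth at least $7$ and $d(G)\ge d$, or
\item[(ii)] $G$ has girth at least $9$ and $d(G)\ge d-1+1/d$.
\end{itemize}
\end{theorem}

The girth in (i) is best possible in a strong sense.

\begin{theorem}\label{thm:six}
There is $\beta>0$ such that, for every sufficiently large $d$, some bipartite graph of girth at least $6$ and average degree at least $d$ has no $K_t$-subdivision with $t\ge(1-\beta)d$.
\end{theorem}

In particular, the constant in the theorem of Liu and Montgomery cannot be taken to be $1-o(1)$. The obstruction is a local one. A subdivision of nearly full order uses nearly all edges at its core vertices, so few vertices can be adjacent to three core vertices. In our example every possible set of core vertices violates this.

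\subsection{Graphs of girth five}
Mader~\cite{M99} asked whether girth $5$ suffices under the minimum degree hypothesis. This is not excluded by Theorem~\ref{thm:six}. We show that any counterexample has an almost extremal $C_4$-free subgraph. Recall that a $C_4$-free graph of average degree $\Omega(d)$ has $\Omega(d^2)$ vertices.

\begin{theorem}\label{thm:five}
Let $d$ be a sufficiently large integer and let $G$ have girth at least $5$ and minimum degree at least $d$. Then $G$ contains a $K_{d+1}$-subdivision, or a subgraph with at most $d^2\log^{11}d$ vertices and average degree at least $d/2000$.
\end{theorem}

\begin{cor}
Let $F$ be a graph with $\mathrm{ex}(n,F)=O(n^{3/2-\gamma})$ for some $0<\gamma<1/2$, such as any even cycle of length at least $6$. For large $d$, every $F$-free graph of girth at least $5$ and minimum degree at least $d$ contains a $K_{d+1}$-subdivision.
\end{cor}
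\begin{proof}
A subgraph on at most $d^2\log^{11}d$ vertices has average degree $O((d^2\log^{11}d)^{1/2-\gamma})=o(d)$.
\end{proof}

\subsection{Crux and linkages}
A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\sm B$ and $B\sm A$. Its \emph{order} is $|A\cap B|$. A vertex set $T$ of even size is \emph{linked} if, for every partition of $T$ into pairs, the pairs can be joined by disjoint paths. A set of $k$ vertices is linked if no separation of order less than $k$ cuts it off from a clique minor, or a suitable dense minor, whose degree is a large enough multiple of $k$~\cite{RS,BT96}. Our main tool replaces degree by crux in this statement, in line with the paradigm proposed in~\cite{crux,IKKL}.

\begin{theorem}\label{thm:link}
Let $k$ be a sufficiently large integer and let $H\subseteq G$ be graphs with $c(H)\ge k\log^{10}k$. Let $T\subseteq V(G)$ have even size at most $k$. Then $T$ is linked in $G$, or $G$ has a separation $(A,B)$ of order less than $|T|$ with $T\subseteq A$ and $|V(H)\sm A|\ge k\log k$.
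\end{theorem}

\noindent\textbf{Organisation.} Section~\ref{sec:tools} lists the tools. Section~\ref{sec:outline} reduces Theorems~\ref{thm:main} and~\ref{thm:five} to Theorem~\ref{thm:link} and two lemmas, which are proved in Sections~\ref{sec:link}--\ref{sec:five}. Section~\ref{sec:six} proves Theorem~\ref{thm:six}, and Section~\ref{sec:end} records what remains open.

\section{Sublinear expanders and other tools}\label{sec:tools}

Logarithms are natural unless a base is shown. For a vertex set $X$, let $\Gamma(X)$ be the set of vertices with a neighbour in $X$, and let $N(X)=\Gamma(X)\sm X$. Put $N[v]=N(v)\cup\{v\}$. We write $e(X)$ for the number of edges inside $X$, and $e(X,Y)$ for the number of adjacent pairs in $X\times Y$. An \emph{$X$--$Y$ path} meets $X$ only in its first vertex and $Y$ only in its last, and may be a single vertex.

We use the following known results.

\begin{theorem}[Koml\'os and Szemer\'edi~\cite{KS}]\label{KS}
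There is $\eps_0>0$ such that every graph $H$ has a subgraph $J$ with $\delta(J)\ge d(H)/4$ in which $|N_J(X)|\ge\eps_0|X|/\log^2(8|J|)$ whenever $|X|\le|J|/2$.
\end{theorem}

\begin{theorem}[Alon, Seymour and Thomas~\cite{AST}]\label{AST}
An $n$-vertex graph with no $K_h$-minor has a separation $(A,B)$ of order at most $h^{3/2}n^{1/2}$ with $|A\sm B|,|B\sm A|\le2n/3$.
\end{theorem}

\begin{theorem}[Robertson and Seymour~{\cite[Section 5]{RS}}]\label{RS}
Let $T\subseteq V(G)$ have even size, and consider a $K_h$-minor of $G$ with $h\ge2|T|$. Then $T$ is linked, or there is a separation $(A,B)$ of order less than $|T|$ such that $T\subseteq A$ and some branch set of the minor avoids $A$.
\end{theorem}

\begin{theorem}[Haxell~\cite{Hax}]\label{Hax}
Let $\mathcal F_1,\dots,\mathcal F_m$ be families of non-empty sets of size at most $L$. Suppose that for every non-empty $I\subseteq\{1,\dots,m\}$ and every set $F$ with $|F|\le2L|I|$, some member of $\bigcup_{i\in I}\mathcal F_i$ avoids $F$. Then one can choose pairwise disjoint sets, one from each family.
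\end{theorem}

\begin{theorem}[Augmenting form of Menger's theorem, see~{\cite[Section 3.3]{Die}}]\label{aug}
Suppose that there are $m$ disjoint $X$--$Y$ paths. Then the last vertices of any at most $m$ disjoint $X$--$Y$ paths are among the last vertices of some $m$ disjoint $X$--$Y$ paths.
\end{theorem}

\begin{theorem}[Moore bound; Alon, Hoory and Linial~\cite{AHL}]
A graph of girth at least $2r+1$ and average degree $x\ge2$ has at least $(x-1)^r$ vertices.
\end{theorem}

In a graph of girth at least $5$,
\begin{equation}\label{eq:one}
\text{a vertex $u\ne v$ has at most one neighbour in $N[v]$.}
\end{equation}
Counting pairs in $X$ with a common neighbour in $Y$ and applying Cauchy--Schwarz also gives
\begin{equation}\label{eq:kst}
e(X,Y)\le|Y|+|X|\sqrt{|Y|}.
\end{equation}
We include proofs of two more standard facts.

\begin{lemma}\label{lem:c6}
In a graph of girth at least $7$, $e(X,Y)\le4(|X||Y|)^{2/3}+4|X|+4|Y|$ for all $X,Y$.
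\end{lemma}
\begin{proof}
The bipartite graph of adjacent pairs between disjoint copies of $X$ and $Y$ has $e=e(X,Y)$ edges and no cycle of length at most $6$. We may assume that $x=e/(2|X|)$ and $y=e/(2|Y|)$ are at least $2$. Deleting vertices of low degree leaves a non-empty subgraph with degrees at least $x$ in $X$ and at least $y$ in $Y$. The paths of length $3$ from one of its vertices in $Y$ have distinct ends. So $|X|\ge y(x-1)(y-1)\ge xy^2/4$, that is, $e^3\le32|X|^2|Y|^2$.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $p$ be a positive integer, and suppose that every subgraph of $G$ on at most $2p$ vertices has average degree less than $h$. Then every set of at most $p$ vertices lies in a set $P$ with $|P|\le2p$ such that each vertex outside $P$ has fewer than $h$ neighbours in $P$.
\end{lemma}
\begin{proof}
Repeatedly add a vertex with at least $h$ neighbours in the current set. After $p$ additions we would have at least $ph$ edges on at most $2p$ vertices, so the process stops earlier.
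\end{proof}

\section{Outline of the main steps}\label{sec:outline}

Here and in Sections~\ref{sec:seven} and~\ref{sec:five}, $d$ is a sufficiently large integer and $k=(d+1)^2$. Since a core vertex may have no edge to spare, we first fix the core vertices together with all their edges, and only then look for the paths.

\begin{defn}[Frame]
A \emph{frame} in $G$ is a set $X$ of $d+1$ vertices, together with sets $D_x\subseteq N(x)$ of size $d$ for $x\in X$, such that each vertex outside $X$ lies in at most two of the sets $D_x$. We write $S=X\cup\bigcup_{x\in X}D_x$, so that $|S|\le k$. The set $S_0\subseteq S$ consists of $X$ and the vertices lying in two of the sets $D_x$.
\end{defn}

\begin{defn}[Trap]
Given a frame and a subgraph $H\subseteq G-S_0$, a \emph{trap} for $H$ is a set $Z\subseteq V(G)\sm X$ with
\[
|N_G(Z)\sm S|<|Z\cap S|\qquad\text{and}\qquad|V(H)\sm(Z\cup N_G(Z))|\ge k\log k.
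\]
The frame is \emph{free} if some $H\subseteq G-S_0$ with $c(H)\ge k\log^{10}k$ has no trap.
\end{defn}

Note that every trap satisfies
\begin{equation}\label{eq:trap}
|N(Z)|\le|N(Z)\sm S|+|S\sm Z|<|S|\le k.
\end{equation}

\begin{lemma}\label{lem:seven}
Every graph as in Theorem~\ref{thm:main} has a subgraph with a free frame.
\end{lemma}

\begin{lemma}\label{lem:five}
Let $G$ have girth at least $5$ and minimum degree at least $d$. If all its subgraphs on at most $d^2\log^{11}d$ vertices have average degree less than $d/2000$, then $G$ has a free frame.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:five}]
By the two lemmas, it suffices to find a $K_{d+1}$-subdivision in a graph $G$ of girth at least $5$ with a free frame. Let $H$ witness that the frame is free.

Call a pair $\{x,y\}\subseteq X$ \emph{short} if $x$ and $y$ are adjacent or $(D_x\cap D_y)\sm X\ne\varnothing$. Join each short pair by the corresponding path of length one or two. These paths lie in $S_0$ and are internally disjoint. Each vertex of $D_x\cap S_0$ gives a short pair containing $x$, and by~\eqref{eq:one} different vertices give different pairs. Hence $|D_x\sm S_0|$ is at least the number of remaining pairs containing $x$. The sets $D_x\sm S_0$ are disjoint. So for each remaining pair we can choose $u_{xy}\in D_x\sm S_0$ and $u_{yx}\in D_y\sm S_0$, with all these vertices distinct. Let $T$ be the set of them. If $T$ is linked in $G-S_0$, we are done.

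Otherwise Theorem~\ref{thm:link} gives a separation $(A,B)$ of $G-S_0$ of order less than $|T|$, with $T\subseteq A$ and $|V(H)\sm A|\ge k\log k$. Put $Z=A\sm B$. The disjoint sets $T\sm Z$ and $N_G(Z)\sm S$ lie in $A\cap B$, so $|N_G(Z)\sm S|<|T\cap Z|\le|S\cap Z|$. As $Z\cup N_G(Z)\subseteq A\cup S_0$, the set $Z$ is a trap, a contradiction.
\end{proof}

\subsection{Proof sketches}
For Theorem~\ref{thm:link}, we route $T$ into an expander inside $H$. The ends of these paths may block each other. We repeatedly discard the blocked part of the expander and reroute, and the crux shows that this soon stops. The ends can then be grown into trees and joined.

For Lemma~\ref{lem:seven}, we pass to a piece with no substantial separation of order less than $k$. This costs about $dk$ in the degree sum. A graph of girth $7$ may have only about $dk$ vertices, so the piece may have no vertex of degree $d$ left. We therefore use two nested pieces, and let a core vertex send half of its edges out of the inner piece. The outer piece is connected well enough to bring them back.

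For Lemma~\ref{lem:five}, we take the core vertices at random from two stars. Then no other vertex is adjacent to three of them, and every relevant neighbourhood keeps a positive proportion of unused vertices.

\section{Linking through a large crux}\label{sec:link}

In this section we prove Theorem~\ref{thm:link}. Assume that there is no separation as in the statement. Let $J\subseteq H$ be given by Theorem~\ref{KS}, and put $n=|J|\ge c(H)$ and $\lambda=\log k$.

Suppose first that $n\ge k^4$, and let $h=\lceil2k\lambda\rceil$. If $J$ had no $K_h$-minor, Theorem~\ref{AST} would give a set of between $n/4$ and $n/2$ vertices with at most $n^{0.9}$ external neighbours, contrary to expansion. So $J$ has a $K_h$-minor. Given a separation $(A,B)$ as in Theorem~\ref{RS}, every branch set that avoids $A\cap B$ would avoid $A$, so that $|V(H)\sm A|\ge h-k\ge k\lambda$. Hence there is no such separation, and $T$ is linked.

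From now on $n<k^4$, and $\Gamma$ and $N$ refer to $J$. Put $s=\lceil k\lambda^9\rceil$ and $L=\lceil\lambda^5\rceil$. For $X\subseteq V(J)$,
\begin{align}
|\Gamma(X)|&\ge20|X|&&\text{if }|X|\le3s,\label{eq:small}\\
|N(X)|&\ge\lambda^{-3}|X|&&\text{if }|X|\le n/2.\label{eq:big}
\end{align}
Indeed, \eqref{eq:big} follows from the choice of $J$. If~\eqref{eq:small} failed, then $X\cup\Gamma(X)$ would have fewer than $63s<c(H)$ vertices and span average degree at least $d(H)/84$.

By our assumption and Menger's theorem, for every $W\subseteq V(J)$ with $|W|\le k$ there are $|T|$ disjoint $T$--$(V(J)\sm W)$ paths in $G$. Call $(W,R)$ \emph{admissible} if $|W|\le k$, the set $R$ consists of the last vertices of such a family of paths, and
\[
|\Gamma(W)\sm(W\cup R)|\le3|W|.
\]
There is an admissible pair with $W=\varnothing$. Fix an admissible pair with $|W|$ maximum.

\begin{claim}\label{cl:reroute}
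Every $X\subseteq V(J)\sm W$ with $|X|\le2s$ satisfies $|\Gamma(X)\sm(W\cup R)|\ge3|X|$.
\end{claim}
\begin{poc}
Suppose that $X$ does not, and let $W'=W\cup X$. Then $|W'|\le3s$ and $|\Gamma(W')\sm(W\cup R)|\le3|W'|$. By~\eqref{eq:small} we get $20|W'|\le4|W'|+k$, so $|W'|\le k$. The paths ending in $R\sm X$ are $T$--$(V(J)\sm W')$ paths. By Theorem~\ref{aug}, there are $|T|$ disjoint $T$--$(V(J)\sm W')$ paths whose set $R'$ of last vertices contains $R\sm X$. Now $W'\cup R'\supseteq W\cup R$, so $(W',R')$ is admissible. This contradicts the choice of $W$.
\end{poc}

Let $M$ be a power of $3$ with $2L\le M<6L$. The next step is the tree embedding argument of Friedman and Pippenger~\cite{FP}.

\begin{claim}\label{cl:trees}
The graph $J-W$ contains disjoint complete ternary trees with $M$ leaves each, one rooted at every vertex of $R$, with the following property. Let $V_0$ be the set of vertices of $J-W$ outside the trees. If $|X|\le2s$ and $X$ consists of leaves and vertices of $V_0$, then $|\Gamma(X)\cap V_0|\ge3|X|$.
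\end{claim}
\begin{poc}
We grow the trees one vertex at a time. Let $Q$ be their current vertex set, so that $|Q|\le9kL$. Let $\mathrm{ch}(x)$ be the current number of children of $x$, which is $0$ for $x\notin Q$. We maintain the inequality
\[
f(X):=|\Gamma(X)\sm(W\cup Q)|-\sum_{x\in X}(3-\mathrm{ch}(x))\ge0
\]
for all $X\subseteq V(J)\sm W$ with $|X|\le2s$. At the start this is Claim~\ref{cl:reroute}, and at the end it gives the required property.

Call such a set $X$ \emph{tight} if $f(X)=0$. By~\eqref{eq:small}, tight sets have size less than $s$. As $f$ is submodular, the union of two tight sets is therefore tight. Suppose that $v$ needs another child, and let $X^*$ be the union of all tight sets not containing $v$. Since $f(X^*)=0\le f(X^*\cup\{v\})$, the vertex $v$ has a neighbour $y\notin W\cup Q\cup\Gamma(X^*)$. Make $y$ a child of $v$. Then $f(X)$ can decrease only if $v\notin X$ and $y\in\Gamma(X)$, and only by one. Such a set $X$ was not tight.
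\end{poc}

A partition of $T$ into pairs induces one of $R$. A \emph{connector} for a pair of roots is a path in $J[V_0]$ with at most $L$ vertices, which starts at a neighbour of a leaf of the first tree and ends at a neighbour of a leaf of the second. The paths from $T$ to $R$ meet $V(J)\sm W$ only in $R$. Hence it suffices to find disjoint connectors, one for each pair. By Theorem~\ref{Hax}, the following claim completes the proof. The combination of a hypergraph matching theorem with a halving argument follows Buci\'c and Montgomery~\cite{BM}.

\begin{claim}
Given $i\ge1$ of the pairs and a set $F$ with $|F|\le2Li$, one of these pairs has a connector avoiding $F$.
\end{claim}
\begin{poc}
For $z\in R$, consider the paths of length between $1$ and $t$ that start at a leaf of the tree of $z$ and have all their other vertices in $V_0\sm F$. Let $B_t(z)$ be the set of their last vertices, and put $B_t(R')=\bigcup_{z\in R'}B_t(z)$. By Claim~\ref{cl:trees}, for integers $x$ with $2Li\le x\le2s$,
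\[
|B_t(R')|\ge x\quad\Longrightarrow\quad|B_{t+1}(R')|\ge3x-|F|\ge2x.
\]
Let $R'$ be any set of $i$ roots. Then $|B_1(R')|\ge3Mi-|F|\ge2Li$, so $|B_t(R')|\ge s$ for some $t\le1+\log_2s$. Hence $|B_{t+1}(R')|\ge2s$, and one half $R''$ of $R'$ has $|B_{t+1}(R'')|\ge s$. After at most $\lceil\log_2k\rceil$ such halvings, we find $z\in R'$ with $|B_{\lambda^2}(z)|\ge s$. Thus fewer than $i$ roots fail this inequality, and it holds for both roots $z,z'$ of one of the given pairs.

At most $11kL\le s/(2\lambda^3)$ vertices of $J$ lie outside $V_0\sm F$. So by~\eqref{eq:big}, the balls in $J[V_0\sm F]$ around $B_{\lambda^2}(z)$ and $B_{\lambda^2}(z')$ grow by a factor of at least $1+\lambda^{-3}/2$ in each step until they exceed $n/2$. As $n<k^4$, they meet within $16\lambda^4$ steps. This gives a connector with $O(\lambda^4)\le L$ vertices.
\end{poc}

\section{Free frames in graphs of girth seven}\label{sec:seven}

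In this section we prove Lemma~\ref{lem:seven}. To treat both cases together, let $r\in\{3,4\}$, $\eps=d^{3-r}$ and $\bar d=d-1+\eps$. Suppose that $G$ has girth at least $2r+1$ and $d(G)\ge\bar d$. By the Moore bound,
\begin{equation}\label{eq:sparse}
\text{any $O(d^2)$ vertices span average degree $O(d^{2/3})$, and hence $o(d^3)$ edges.}
\end{equation}

\subsection{Two nested pieces}
We adapt Mader's method for finding highly connected subgraphs~\cite{M72}. Call a vertex set $Y$ \emph{large} if $|Y|\ge100d^2$, and put
\[
a(Y)=\bar d\,|Y|-2e(Y).
\]
A large set $Y$ with $a(Y)\le1.2d^3$ spans average degree at least $0.98d$, so $|Y|\ge0.9d^3$. Using this size bound and then the Moore bound again, we obtain
\begin{equation}\label{eq:gap}
d(G[Y])\ge d-3\qquad\text{and}\qquad\eps|Y|\ge\eps(d-4)^r=(1-o(1))d^3.
\end{equation}

Let $V$ be a minimal large set with $a(V)\le0.6d^3$; the set $V(G)$ shows that one exists. Replace $G$ by $G[V]$. By minimality and~\eqref{eq:sparse}, every proper subset $Y$ of $V$ has $a(Y)\ge0$. Moreover $a(V\sm\{v\})>a(V)$ for each vertex $v$, which gives $\delta(G)\ge d/2$.

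Call a separation \emph{substantial} if both its sides are large proper subsets of the vertex set. Any separation $(A,B)$ of $G$ has $a(A)+a(B)\le a(V)+d|A\cap B|$. Therefore
\begin{equation}\label{eq:outer}
\text{every substantial separation of $G$ has order greater than $0.6d^2$.}
\end{equation}

For $Y\subseteq V$, let $\partial Y$ be the set of vertices of $Y$ with a neighbour outside $Y$, and put
\[
b(Y)=a(Y)+\frac d{20}|\partial Y|.
\]
Let $U$ be a minimal large set with $b(U)\le1.2d^3$; the set $V$ shows that one exists. Then~\eqref{eq:gap} holds for $U$. Either $U=V$ or $a(U)>0.6d^3$, and in both cases $|\partial U|\le12d^2$. In particular $U^\circ:=U\sm\partial U$ is non-empty. A separation $(A,B)$ of $G[U]$ has $|\partial A|+|\partial B|\le|\partial U|+2|A\cap B|$, so $b(A)+b(B)\le b(U)+1.1d|A\cap B|$. Therefore
\begin{equation}\label{eq:inner}
\text{every substantial separation of $G[U]$ has order greater than $1.09d^2>k$.}
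\end{equation}

\begin{claim}\label{cl:few}
If $|F|\le d^{1.96}$, then $e(F,U)=o(\eps|U|)$.
\end{claim}
\begin{poc}
Apply Lemma~\ref{lem:closure} to $\partial U$, with $p=12d^2$ and $h=d/4$, to get a set $P$. Then $K=U\sm P$ spans minimum degree at least $d/4$. For $v\in V$, the paths of length $r$ from $v$ with all other vertices in $K$ have distinct ends. Hence $|N(v)\cap K|(d/4-1)^{r-1}\le|U|$, which gives $e(F,K)=O(|F|\eps|U|/d^2)$. Also $e(F,P)=o(d^3)=o(\eps|U|)$, by~\eqref{eq:sparse} and~\eqref{eq:gap}.
\end{poc}

For $v\in U$, put $d^+(v)=|N(v)\sm U|$. Let $M_v$ consist of all neighbours of $v$ in $U$ and $\min\{d^+(v),\lceil d/2\rceil\}$ of its neighbours outside $U$.

\begin{claim}\label{cl:next}
If $|F|\le d^{1.96}$, then some $v\in U\sm F$ has $|M_v\sm F|\ge d$.
\end{claim}
\begin{poc}
Let $\sigma=\sum_{v\in U}\min\{d^+(v),d/2\}$ and $U_1=\{v\in U:d^+(v)<d/2\}\supseteq U^\circ$. Then
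\[
-0.6d^3\le a(V\sm U_1)-a(V)\le-\bar d\,|U_1|+2e(U)+2\sum_{v\in U_1}d^+(v)\le-a(U)+2\sigma.
\]
As $a(U)\le1.2d^3$, this and~\eqref{eq:gap} give
\[
\sum_{v\in U}(|M_v|-d+1)\ge\eps|U|-a(U)+\sigma\ge\eps|U|-0.9d^3\ge\eps|U|/20.
\]
The summand for $v\in F$ is at most $|N(v)\cap U|$. If the claim fails, the summand for $v\notin F$ is at most $|N(v)\cap F|$. The sum is then at most $2e(F,U)$, contradicting Claim~\ref{cl:few}.
\end{poc}

\subsection{Building the frame}

\begin{claim}\label{cl:frame}
There is a frame with $|S_0|\le d^{1.96}$ and $|S\sm U^\circ|\le0.51d^2$, such that every vertex outside $X$ has at least $d^{0.7}$ neighbours outside $S$.
\end{claim}
\begin{poc}
We choose the pairs $(x,D_x)$ in $d+1$ rounds, and write $X,S,S_0$ for the sets built so far. Call a vertex \emph{heavy} if it has at least $d^{0.95}$ neighbours in $S\cup\partial U$. Since $|S\cup\partial U|\le14d^2$, Lemma~\ref{lem:c6} shows that there are always $O(d^{1.15})$ heavy vertices.

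When a vertex outside $X$ is heavy for the first time, at the start or after a round, we \emph{reserve} $\lceil d^{0.7}\rceil$ of its neighbours outside $S$. This is possible because its degree is at least $d/2$ and, by~\eqref{eq:one}, it has at most $d^{0.95}+1$ neighbours in $S$ at that time.

In each round, let $F$ consist of $S_0$, the heavy vertices and the reserved vertices. We choose $x\in U\sm F$ and a set $D_x\subseteq M_x\sm F$ of size $d$. As $x$ is not heavy, the round adds at most $d^{0.95}+1$ vertices to $S_0$. Thus at all times
\[
|F|\le(d+1)(d^{0.95}+1)+O(d^{1.85})\le d^{1.96},
\]
and Claim~\ref{cl:next} allows the next choice.

No vertex lies in three of the sets $D_x$, so we obtain a frame. Each round adds at most $1+\lceil d/2\rceil+d^{0.95}$ vertices to $S\sm U^\circ$. Reserved vertices never enter $S$, and a vertex which is not heavy has at least $d/2-d^{0.95}$ neighbours outside $S$.
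\end{poc}

\subsection{The frame is free}
Let $H=G[U\sm S_0]$. By~\eqref{eq:gap} and Claim~\ref{cl:few} we have $d(H)\ge d-4$, so the Moore bound gives $c(H)=\Omega(d^3)\ge k\log^{10}k$. Suppose that $Z$ is a trap for $H$.

The set $Z\cup(N(Z)\sm S)$ has fewer than $2|Z|$ vertices, and by Claim~\ref{cl:frame} it spans average degree at least $d^{0.7}/2$. Hence $|Z|>200d^2$ by~\eqref{eq:sparse}.

Put $A=U\cap(Z\cup N(Z))$ and $B=U\sm Z$. By~\eqref{eq:trap}, $(A,B)$ is a separation of $G[U]$ of order less than $k$. The set $B\sm A$ is large, since $Z$ is a trap. By~\eqref{eq:inner}, the set $Z\cap U$ is not large, so $e(A)=o(d^3)$. Now $b(B)\ge b(U)$ by the minimality of $U$, and $\partial B\subseteq\partial U\cup N(Z)$. Thus
\[
0\le b(B)-b(U)\le-\bar d\,|Z\cap U|+2e(A)+dk/20,
\]
which gives $|Z\cap U|\le0.06d^2$.

It follows that $Z'=Z\sm U$ is large. It has no neighbour in $U^\circ$, so $(Z'\cup N(Z'),V\sm Z')$ is a substantial separation of $G$. Every vertex of $N(Z')$ lies in $Z\cap\partial U$, in $N(Z)\sm S$, or in $S\sm(Z\cup U^\circ)$. As $|N(Z)\sm S|<|Z\cap S|$, we obtain
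\[
|N(Z')|\le|Z\cap\partial U|+|Z\cap S|+|S\sm(Z\cup U^\circ)|\le|Z\cap U|+|S\sm U^\circ|\le0.57d^2.
\]
This contradicts~\eqref{eq:outer} and proves Lemma~\ref{lem:seven}.

\section{Free frames in graphs of girth five}\label{sec:five}

In this section we prove Lemma~\ref{lem:five}. Put $s=d^2\log^{11}d$ and $L=\lceil\log^2d\rceil$. Let $U$ be a minimal set with $|U|\ge k$ and $|N(U)|\le2k$; the set $V(G)$ shows that one exists. The set $U\cup N(U)$ has at most $3|U|$ vertices and spans average degree at least $d/3$, so $|U|\ge s/3$.

By Lemma~\ref{lem:closure} there is $P\supseteq N(U)$, with $|P|\le4k$, such that $K=U\sm P$ spans minimum degree at least $d/2$. All neighbours of vertices in $U$ lie in $K\cup P$. Let $P_1$ be a maximal subset of $P$ with $|\Gamma(P_1)\cap K|\le L|P_1|$, and put $P_2=P\sm P_1$. By maximality, $|\Gamma(Y)\cap K|\ge L|Y|$ for all $Y\subseteq P_2$. Hall's theorem then gives disjoint sets $M_z\subseteq N(z)\cap K$ of size $L$, for $z\in P_2$.

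Call the vertices of $K\sm\Gamma(P_1)$ \emph{good}. The set $F=P\cup(\Gamma(P_1)\cap K)$ has size $O(d^2\log^2d)=o(|U|)$, and $e(F,U)=o(d|U|)$ by~\eqref{eq:kst}. So there are distinct good vertices $v_1,v_2$, each with at least $0.95d$ good neighbours. As they have at most one common neighbour, we may fix a set $I\subseteq(N(v_1)\cup N(v_2))\sm\{v_1,v_2\}$ of $\lceil1.8d\rceil$ good vertices. For each $x\in I\cup\{v_1,v_2\}$, fix a set $D_x$ of $d$ neighbours. By~\eqref{eq:one}, every vertex other than $v_1,v_2$ lies in at most two of these sets.

\begin{claim}\label{cl:stars}
Some $X$ with $\{v_1,v_2\}\subseteq X\subseteq I\cup\{v_1,v_2\}$ gives a frame such that every $z\in K\sm X$ has at least $d/20$ neighbours in $K\sm S$, and every $z\in P_2$ has $|M_z\sm S|\ge3$.
\end{claim}
\begin{poc}
Form $X^+$ from $\{v_1,v_2\}$ by adding each vertex of $I$ independently with probability $0.6$. With high probability $|X^+|\ge d+1$. For $z\notin\{v_1,v_2\}$ put
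\[
S_z=\bigcup_{x\in X^+\sm\{z\}}(\{x\}\cup D_x).
\]
Let $M\subseteq N(z)$ have size at least $L$. By~\eqref{eq:one}, at most two vertices of $M$ lie in $N[v_1]\cup N[v_2]$. Each of the others avoids $S_z$ with probability at least $0.16$. These events are independent, because $|D_x\cap M|\le1$ for $x\ne z$. By Chernoff's bound,
\begin{equation}\label{eq:chernoff}
|M\sm S_z|\ge|M|/10\quad\text{with probability }1-e^{-\Omega(\log^2d)}.
\end{equation}

Let $S^*$ be the union of the sets $\{x\}\cup D_x$ over all $x\in I\cup\{v_1,v_2\}$. Then $|S^*|\le2k$, so by Lemma~\ref{lem:closure} at most $4k$ vertices have $d/4$ or more neighbours in $S^*$. Apply~\eqref{eq:chernoff} with $M=N(z)\cap K$ to each such $z\in K\sm\{v_1,v_2\}$, and with $M=M_z$ to each $z\in P_2$. With high probability all these $O(d^2)$ events hold. A vertex of $K$ with fewer than $d/4$ neighbours in $S^*$ has at least $d/4$ neighbours in $K\sm S^*$.

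Now take any $X\subseteq X^+$ of size $d+1$ containing $v_1$ and $v_2$. This gives a frame, and $S\subseteq S_z$ for all $z\notin X$.
\end{poc}

The graph $H=G[K\sm S]$ has minimum degree at least $d/20$, so $c(H)>s\ge k\log^{10}k$. Suppose that $Z$ is a trap for $H$. The sets $U_1=U\cap Z$ and $U_2=U\sm(Z\cup N(Z))$ satisfy
\[
N(U_1)\subseteq N(Z)\cup(N(U)\cap Z),\qquad N(U_2)\subseteq N(Z)\cup(N(U)\sm Z).
\]
By~\eqref{eq:trap}, one of these two neighbourhoods has size at most $2k$. Since $|U_2|\ge k$, the minimality of $U$ forces $|U_1|<k$.

Put $Z_1=Z\cap K$, $Z_2=Z\cap P_2$ and $Q=Z_1\cup(N(Z)\sm S)$. The vertices of $X$ are good, so $S\subseteq K\cup P_2$. Also, $Q$ contains every vertex of $K\sm S$ with a neighbour in $Z$. Claim~\ref{cl:stars} and the definition of a trap now give
\[
3|Z_2|\le|Q|<|Z_1|+|Z\cap S|\le2|Z_1|+|Z_2|.
\]
Hence $|Z_2|<|Z_1|$ and $|Q|<3|Z_1|<3k$. Every vertex of $Z_1$ has at least $d/20$ neighbours in $Q$, so $d(G[Q])>d/60$. This contradiction proves Lemma~\ref{lem:five}.

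\section{A construction of girth six}\label{sec:six}

Consider the projective plane over $\mathbb F_q$, where $q$ is a large prime. It has $n=q^2+q+1$ points. Fix $\eta=10^{-5}$. Call a set $X$ of $m=\lfloor q/3\rfloor$ points a \emph{near-arc} if
\[
w(X):=\sum_{\text{lines }\ell}\max\{|\ell\cap X|-2,0\}\le\eta q^2.
\]

\begin{lemma}\label{lem:containers}
There is a family of at most $e^{41q}$ point sets, each of size at most $10^7q$, such that every near-arc has at least half of its points in one member of the family.
\end{lemma}

Container arguments have been used for arcs, which are the sets with $w(X)=0$; see~\cite{RW,CLNZ,Nen}. A near-arc, however, may have very many collinear triples, and may even be a subset of a line. We therefore need a statistic in which each line has bounded weight, and which can still be recovered from a sparse sample of $X$. The idea for this comes from estimators for the number of unseen species~\cite{OSW}.

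\begin{proof}
The Laguerre polynomials $L_j(x)=\sum_i\binom ji(-x)^i/i!$ satisfy $|L_j(x)|\le e^{x/2}$ for all $j\ge0$ and $x\ge0$; see~\cite[Section 7.21]{Sze}. Put $\sigma=20/\log q$ and $\theta=(1-\sigma)/\sigma$, and define
\[
\omega(i)=27-\frac{52(-\theta)^i-25(-2\theta)^i}{i!},\qquad
g(j)=27-(1-\sigma)^j\big(52L_j(1)-25L_j(2)\big).
\]
Expanding the expectation gives $\mathbb E\,\omega(\mathrm{Bin}(j,\sigma))=g(j)$. Moreover,
\[
|\omega(i)|\le104e^{2\theta}\le104q^{0.1},\quad|g(j)|\le200,\quad g(0)=0,\quad g(1)=2+o(1),\quad g(2)=28+o(1).
\]
For a point $p$ and a point set $Y$, let $\hat f_Y(p)=\sum_{\ell\ni p}\omega(|(\ell\cap Y)\sm\{p\}|)$. Consider the sets $\{p:\hat f_Y(p)\le\tau\}$, where $|Y|\le\sigma q$ and $\tau\in\{0,\dots,q^2\}$. Our family consists of those that have size at most $10^7q$. It has at most $(n+1)^{\sigma q}(q^2+1)\le e^{41q}$ members.

Let $X$ be a near-arc, and set
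\[
f(p)=\sum_{\ell\ni p}g(|(\ell\cap X)\sm\{p\}|),\qquad f^*(p)=\sum_{\ell\ni p}g(|\ell\cap X|).
\]
These functions agree outside $X$. Let $n_j$ be the number of lines with exactly $j$ points of $X$, and write $n_2=bq^2$. We have $\sum_{j\ge3}jn_j\le3\eta q^2$, so $n_1+2n_2\ge m(q+1)-3\eta q^2$. The mean $\mu$ of $f^*$ over all points therefore satisfies
\[
\mu=\frac{q+1}n\sum_jn_jg(j)\ge\big(2/3+24b-206\eta-o(1)\big)q\ge(0.66+24b)q.
\]
Let $A$ be the point--line incidence matrix. Then $A^{\mathsf T}A-qI$ is the all-ones matrix, so $\sum_p(f^*(p)-\mu)^2\le200^2qn$. Hence at most $5\cdot10^6q$ points have $f^*(p)\le\mu-0.1q$. On the other hand,
\[
\sum_{x\in X}|f(x)|\le2n_2|g(1)|+600\eta q^2=(4b+600\eta+o(1))q^2.
\]
By Markov's inequality, at least half of the points $x\in X$ have $f(x)\le(24b+0.04)q\le\mu-0.6q$.

Let $Y$ contain each point of $X$ independently with probability $\sigma$. The lines through $p$ are disjoint outside $p$. So $\hat f_Y(p)$ is a sum of $q+1$ independent terms, each $O(q^{0.1})$ in absolute value, and its expectation is $f(p)$. By the inequalities of Hoeffding and Markov, some choice of $Y$ has $|Y|\le\sigma q$ and $|\hat f_Y(p)-f(p)|\le q^{0.7}$ for every $p$. With $\tau=\lfloor\mu-0.3q\rfloor$, the set $\{p:\hat f_Y(p)\le\tau\}$ contains at least half of $X$ and has size at most $m+5\cdot10^6q\le10^7q$.
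\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
Let $\phi>0$ be a small constant. Declare each point and each line \emph{special} independently with probability $\phi$. By Lemma~\ref{lem:containers}, the probability that the special points contain a near-arc is at most
\[
e^{41q}\,2^{10^7q}\phi^{q/7},
\]
which is $o(1)$ if $\phi$ is small enough. The same holds for the special lines in the dual plane.

Take the incidence graph of the plane, which is bipartite and has girth $6$. Form $G$ by deleting each edge with no special end independently with probability $\eta$. Put $\kappa=1-\eta(1-\phi)$ and $\xi=\eta\phi(1-\phi)$. By Chernoff's bound, with high probability every non-special vertex has degree $(\kappa+o(1))q$, and $d(G)=(\kappa+\xi+o(1))q$. Fix an outcome with all these properties.

Suppose that $G$ has a $K_t$-subdivision with $t\ge(\kappa+\xi/2)q$. Then $t\le q+2$ and all core vertices are special. By duality we may assume that they include a set $X$ of $m$ points. The subdivision omits exactly $q+2-t\le\eta q+2$ of the incidences at each point of $X$. It uses at most two incidences on any line that is not a core vertex. By~\eqref{eq:kst}, the lines that are core vertices have $O(q^{3/2})$ incidences with $X$. Therefore
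\[
w(X)\le m(\eta q+2)+O(q^{3/2})\le\eta q^2,
\]
so $X$ is a near-arc of special points, a contradiction.

Finally, given a large $d$, the prime number theorem provides a prime $q$ with $d\le(\kappa+0.9\xi)q\le(1+o(1))d$. Then $d(G)\ge d$, and $G$ is as required with $\beta=\xi/3$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Theorems~\ref{thm:main} and~\ref{thm:six} settle the girth needed under average degree $d$, for large $d$. Two related thresholds are not determined here.

Under minimum degree $d$, the threshold for large $d$ is now known to be $5$, $6$ or $7$. Mader's question remains open for graphs containing the dense subgraph of Theorem~\ref{thm:five}. In a graph with $O(d^2)$ vertices most paths of the subdivision must have bounded length, and our linkage theorem does not provide this.

Under average degree $d-1+\eps$, with $\eps>0$ small and fixed, the threshold for large $d$ is $7$, $8$ or $9$. We expect it to be $7$.

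\end{document}
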